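\documentclass[]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\ii}{^{-1}}
\newcommand{\bt}{b_1^{(2)}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Cx}{C}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\diam}{diam}

\title{Volume vs.\ Complexity of\\ Measure Equivalent Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the index of a measure equivalence between non-elementary hyperbolic groups is bounded linearly by the number of simplices in a classifying space. No integrability is assumed. It follows that the index depends only on the two groups, and that the $\mathrm{II}_1$ factor of every free ergodic probability measure preserving action of a non-elementary hyperbolic group has trivial fundamental group. In contrast, we give a CAT(0) group without Euclidean factor that has isomorphic subgroups of different finite indices.
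\end{abstract}

\section{Introduction}

\paragraph{Complexity vs measured volume.}
Let $\Gamma$ be a finite-index subgroup of a one-ended hyperbolic group $\Lambda$. Lazarovich showed that the number of simplices needed to build a classifying space for $\Gamma$ grows linearly with $[\Lambda:\Gamma]$, first under a stability assumption \cite{L1} and then in general \cite{L2}. As a result, the isomorphism type of $\Gamma$ determines its index.

The index also makes sense for Gromov's measure equivalence. This relation is much more flexible than commensurability: it identifies surface groups with free groups, for example. We show that the bound survives in this setting.

A \emph{$(\Gamma,\Lambda)$-coupling} is a standard $\sigma$-finite measure space $(\Omega,m)$ with commuting measure preserving actions of $\Gamma$ on the left and $\Lambda$ on the right, each with a fundamental domain of finite positive measure. Its \emph{volume}, or index, is
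\[\Vol(\Omega)=m(\Gamma\backslash\Omega)/m(\Omega/\Lambda).\]
If $\Gamma\le\Lambda$ has finite index, then $\Omega=\Lambda$ has volume $[\Lambda:\Gamma]$. If $\Gamma,\Lambda$ are lattices in a locally compact group $G$, then the volume of $\Omega=G$ is the ratio of their covolumes.

The \emph{complexity} $\Cx_2(\Gamma)$ is the least number of orbits of cells of dimension $\le2$ in a contractible $\Delta$-complex with a free $\Gamma$-action. It is finite for every hyperbolic group, with or without torsion. It is at most the number of simplices in any Eilenberg--MacLane $\Delta$-complex for $\Gamma$.

\begin{theoremA}\label{A}
Let $\Lambda$ be a non-elementary hyperbolic group. There exists $\alpha=\alpha(\Lambda)>0$ such that for every hyperbolic group $\Gamma$ and every $(\Gamma,\Lambda)$-coupling $\Omega$,
\[\alpha\cdot\Vol(\Omega)\le\Cx_2(\Gamma).\]
\end{theoremA}

For many groups $\Lambda$ we can say more: $\Gamma$ need not be hyperbolic, and only a presentation is needed. Let $\bt$ denote the first $\ell^2$-Betti number. Let $T(\Gamma)$ be Delzant's invariant \cite{D2}, the least number of relators of length $3$ among finite presentations with all relators of length $\le3$.

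\begin{theoremA}\label{B}
Let $\Lambda$ be a hyperbolic group with $\bt(\Lambda)=0$ and $H^2(\Lambda;\bbZ\Lambda)\ne0$. There exists $\alpha=\alpha(\Lambda)>0$ such that for every finitely presented group $\Gamma$ and every $(\Gamma,\Lambda)$-coupling $\Omega$,
\[\alpha\cdot\Vol(\Omega)\le T(\Gamma).\]
\end{theoremA}

This applies to hyperbolic free-by-cyclic groups, and to all one-ended hyperbolic groups with $\bt=0$ that split over $\bbZ$. The assumption on $\bt$ is needed, as one sees by coupling a surface group with a free group.

\emph{Sketch of proof of Theorem \ref{A}.}
If $\bt(\Lambda)>0$ the theorem follows from Gaboriau's proportionality theorem \cite{Gab}, so let $\bt(\Lambda)=0$. A coupling gives a random map $f:\Gamma\to\Lambda$, with no control on how far it stretches edges. In \S\ref{sec:round} we show that each triangle of a $\Gamma$-complex is nevertheless \emph{singular} at only boundedly many points of $\Lambda$, on average. It remains to prove that every point of $\Lambda$ sees a singular triangle.

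If some point sees none, then a compactly supported cohomology class of $\Lambda$ acquires a random primitive. That primitive may have infinite support, so this is not yet a contradiction. In degree two we compare independent copies of the primitive and take a majority vote, which produces a primitive with finite support (\S\ref{sec:two}). This settles the case $H^2(\Lambda;\bbZ\Lambda)\ne0$.

If instead $H^2(\Lambda;\bbZ\Lambda)=0$, an isoperimetric inequality lets us make the coupling integrable (\S\ref{sec:int}). We can then use a class of higher degree (\S\ref{sec:lower}).

\paragraph{Self-couplings and fundamental groups.}
Gaboriau's theorem determines the volume of a coupling as soon as some $\ell^2$-Betti number is non-zero. Many hyperbolic groups have no such number. Theorem \ref{A} provides a substitute that never vanishes.

\begin{theoremA}\label{C}
There is an isomorphism invariant $v(\Lambda)\in(0,\infty)$ of non-elementary hyperbolic groups such that every coupling $\Omega$ between two such groups $\Gamma,\Lambda$ satisfies
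\[\Vol(\Omega)=v(\Gamma)/v(\Lambda).\]
In particular, every self-coupling of a non-elementary hyperbolic group has volume $1$.
\end{theoremA}

An isomorphism between finite-index subgroups gives a self-coupling, so this contains the finite index rigidity theorem of \cite{L2}.

Recall that the \emph{fundamental group} of a $\mathrm{II}_1$ factor, or of an ergodic equivalence relation, is the group of all $t>0$ for which it is isomorphic to its amplification by $t$. Combining Theorem \ref{C} with the uniqueness of Cartan subalgebras, due to Popa and Vaes \cite{PV}, gives the following.

\begin{theoremA}\label{D}
Let $\Lambda\curvearrowright Z$ be any essentially free ergodic probability measure preserving action of any non-elementary hyperbolic group. Then the orbit equivalence relation and the factor $L^\infty(Z)\rtimes\Lambda$ have trivial fundamental group.
\end{theoremA}

\paragraph{Non-positive curvature.}
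In \cite{L1} it is asked whether complexity bounds covolume for lattices on a geodesically complete CAT(0) space without Euclidean factor, and which groups have isomorphic subgroups of different finite indices. A simple example shows that in the CAT(0) setting no isomorphism invariant at all is comparable to the covolume.

\begin{theoremA}\label{E}
There is a right-angled Artin group $G$, acting geometrically on a geodesically complete CAT(0) cube complex without Euclidean factor, that contains isomorphic subgroups of indices $n$ and $n^2$ for every $n\ge1$.
\end{theoremA}

\paragraph{Related results and open questions.}
Finite index rigidity has been extended to many relatively hyperbolic groups \cite{LRS}, and to free-by-cyclic groups with monodromy of infinite order \cite{GL}. For \emph{integrable} couplings between closed aspherical manifolds with hyperbolic fundamental groups, Bader, Furman and Sauer used simplicial volume to control the index \cite{BFS1,BFS2}. For groups with a non-zero $\ell^2$-Betti number, Theorem \ref{D} follows from \cite{Gab} and \cite{PV}.

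Several of our ideas come from earlier work. The plan of playing singular triangles against Bestvina--Mess cohomology is that of \cite{L1,L2}, which builds on Rips--Sela \cite{RS} and Delzant \cite{D1}. Our random rounding stands in for Mineyev's bicombing \cite{Min}. Lemma \ref{lem:vanish} is a variant of the vanishing of cohomology with coefficients in affiliated operators \cite{PT}. Section \ref{sec:int} is a measured counterpart of the work of Lazarovich, Suraj Krishna and Mj on average distortion of commensurators \cite{LSM}. They prove an inequality like Lemma \ref{lem:cofill} with coefficients in $\bbZ/2$; we need integer coefficients and give a proof. Its use of many disjoint arcs is suggested by Mackay \cite{Mac}. The definition of $v$ is modelled on Reznikov's volumes of groups, as used in \cite{L2}.

\begin{question}
Does Theorem \ref{A} hold when $\Gamma$ is only assumed to be of type $F$?
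\end{question}
\begin{question}
Which right-angled Artin groups have isomorphic subgroups of different finite indices?
\end{question}

\section{Couplings and thin cochains}\label{sec:couplings}

Each group comes with a finite symmetric generating set $S$, its word metric $d$, and the balls $B_r$ around $1$. The letter $C$ denotes constants that may change from line to line. We write $\delta$ for the coboundary and $|\cdot|_1$ for the $\ell^1$-norm of a cochain.

\paragraph{Complexes.}
Let $P(\Gamma)$ be the $\Delta$-complex whose simplices are the ordered tuples in $\Gamma$ of diameter $\le D$. The action of $\Gamma$ is free, with finitely many orbits in each dimension. For finitely presented $\Gamma$ we take $D$ so large that $P(\Gamma)$ is simply connected.

Suppose $\Gamma$ is hyperbolic. For a finite non-empty $\sigma\subset\Gamma$, let $\Hull(\sigma)$ be the set of vertices on geodesics between points of $\sigma$. It is connected in the Cayley graph and uniformly quasiconvex, and it has at most $C|\sigma|^2(1+\diam\sigma)$ points. By Rips' argument \cite{GH} we may take $D$ so large that $P(\Gamma)$ and the subcomplexes spanned by hulls are contractible. The finitely supported integer cochains on $P(\Gamma)$ then compute $H^*(\Gamma;\bbZ\Gamma)$. By Bestvina--Mess \cite{BM},
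\[H^n(\Gamma;\bbZ\Gamma)\cong\check H^{n-1}(\partial\Gamma;\bbZ)\qquad\text{(reduced)},\]
and this group is non-zero for $n=\dim\partial\Gamma+1$. If $\Gamma$ is one-ended, this $n$ is at least $2$.

For a set $A$, let $\calS_*(A)$ be the oriented chain complex of the full simplex on $A$. It is acyclic, and tuples with repeated entries are zero in it. There is a natural chain map $\iota:C_*(P(\Gamma))\to\calS_*(\Gamma)$.

By a \emph{$\Gamma$-complex} $K$ we mean either a $\Delta$-complex with a free $\Gamma$-action, or the Cayley complex of a presentation with relators of length $\le3$. An equivariant map $K^{(0)}\to\Gamma$ induces a chain map $j:C_*(K)\to\calS_*(\Gamma)$. It assigns a triple in $\Gamma$ to each triangle of $K$, and it kills $2$-cells with fewer than three sides.

\paragraph{Couplings.}
Let $\Omega$ be a $(\Gamma,\Lambda)$-coupling, with fundamental domains $X$ for $\Lambda$ and $Y$ for $\Gamma$. Thus $\Vol(\Omega)=m(Y)/m(X)$. Define $f_\omega:\Gamma\to\Lambda$ and $h_\omega:\Lambda\to\Gamma$ by
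\[\gamma\ii\omega f_\omega(\gamma)\in X,\qquad h_\omega(\lambda)\ii\omega\lambda\in Y.\]
They satisfy
\[f_{\gamma\omega\lambda}(\gamma\gamma')=\lambda\ii f_\omega(\gamma'),\qquad h_{\gamma\omega\lambda}(\lambda\ii\lambda')=\gamma h_\omega(\lambda').\]
For measurable $F\ge0$ we have the \emph{mass transport} identity
\begin{equation}\label{mt}
\int_Y\sum_{\gamma}F(\gamma\ii\omega)\,dm=\int_\Omega F\,dm=\int_X\sum_\lambda F(\omega\lambda)\,dm.
\end{equation}
We call $X$ \emph{integrable} if $\int_Xd(f_\omega(1),f_\omega(s))\,dm<\infty$ for all $s\in S$. Integrability of $Y$ is defined in the same way using $h$.

Exchanging the two sides gives the \emph{opposite} coupling, of volume $1/\Vol(\Omega)$. If $\Omega'$ is a $(\Lambda,\Lambda')$-coupling, then $(\Omega\times\Omega')/\Lambda$ is a $(\Gamma,\Lambda')$-coupling of volume $\Vol(\Omega)\Vol(\Omega')$.

Amenability is a measure equivalence invariant, and Gaboriau \cite{Gab} proved that
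\begin{equation}\label{gab}
\bt(\Gamma)=\Vol(\Omega)\cdot\bt(\Lambda).
\end{equation}
A finitely generated non-amenable group with $\bt=0$ is one-ended and satisfies $H^1(\Gamma;\ell^2\Gamma)=0$ \cite{BV}.

\paragraph{Thin families.}
Let $W$ be a finite measure space of parameters, possibly a point. For a function $F$ on $\Omega\times W$ and $p\in\{1,2\}$ put
\[\|F\|_p(\omega)=\Big(\int_W\sum_\lambda|F(\omega\lambda,w)|^p\,dw\Big)^{1/p},\qquad\|F\|=\|F\|_1.\]
A \emph{family of cochains} on a $\Gamma$-complex is a measurable assignment $(\omega,w)\mapsto a_{\omega,w}$ with $a_{\gamma\omega,w}(\gamma\sigma)=a_{\omega,w}(\sigma)$. For each cell $\sigma$ it gives a function $a(\sigma)$ on $\Omega\times W$. The family is \emph{thin} if $\|a(\sigma)\|<\infty$ almost everywhere, for every $\sigma$. By \eqref{mt},
\begin{equation}\label{mt2}
\int_{Y\times W}|a_{\omega,w}|_1=\sum_{\sigma\bmod\Gamma}\int_X\|a(\sigma)\|\,dm.
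\end{equation}
So $a$ is thin whenever the left side is finite. In general the members of a thin family may have infinite support.

\begin{lemma}\label{lem:vanish}
Let $\Gamma$ be finitely presented and non-amenable, with $\bt(\Gamma)=0$. Every thin family of real $1$-cocycles on $P(\Gamma)$ is the coboundary of a thin family of $0$-cochains.
\end{lemma}

\begin{proof}
Write $(\gamma F)(\omega,w)=F(\gamma\ii\omega,w)$. Summing the given family along a path from $1$ to $\gamma$ gives functions $a(\gamma)$ with $a(\gamma\gamma')=a(\gamma)+\gamma a(\gamma')$. We need a function $u$ with $\|u\|<\infty$ a.e.\ and $a(s)=su-u$ for $s\in S$. The required family is then $u_{\omega,w}(\gamma)=u(\gamma\ii\omega,w)$.

\emph{Step 1: a weak-type inequality.} If $\|F\|_p<\infty$ a.e.\ and $R>0$, then
\begin{equation}\label{weak}
m\{\omega\in X:\|F\|_p>R\}\le C\sum_{s\in S}\int_X\min\big(1,\|sF-F\|_p/R\big)^p\,dm.
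\end{equation}
To see this, let $G=F/\max(R,\|F\|_p)$. Then $G\in L^p(\Omega\times W)$, and $\|G\|_p=1$ wherever $\|F\|_p>R$. Radial retraction onto a ball is $2$-Lipschitz, so
\[\|sG-G\|_p\le2\min(1,\|sF-F\|_p/R).\]
Non-amenability, applied on each $\Gamma$-orbit, gives $\int|G|^p\le C\sum_s\int|sG-G|^p$. This proves \eqref{weak}.

\emph{Step 2: an $\ell^2$ primitive.} In this step we regard $\Omega\times W$ as a coupling without parameters, and call it $\Omega$. We have $\|a(s)\|_2<\infty$ a.e.

Fix $R$. Call $(\gamma,s)$ \emph{bad} for $\omega$ if the vector
\[\xi_{\gamma,s}=\big(a(s)(\gamma\ii\omega\lambda)\big)_\lambda\in\ell^2\Lambda\]
has norm $>R$. Let $\Pi^R_\omega$ be the projection onto the orthogonal complement of all the bad vectors. It is unchanged when $\omega$ is replaced by $\gamma\omega$, and it is $\Lambda$-equivariant. Applied along $\Lambda$-orbits, it therefore defines an operator $\Pi^R$ on functions with $\|F\|_2<\infty$ a.e., and this operator commutes with $\Gamma$.

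We have $\|\Pi^Ra(s)\|_2\le R$. Hence $\Pi^Ra$ is a cocycle with values in $L^2(\Omega)$, which is a multiple of $\ell^2\Gamma$. So $\Pi^Ra(s)=su_R-u_R$ for some $u_R\in L^2(\Omega)$.

We claim that $\Pi^R_\omega$ increases strongly to $1$ for a.e.\ $\omega$. Put
\[\varepsilon_R=\sum_sm\{\omega\in X:\|a(s)\|_2>R\},\]
which tends to $0$. Let $A_\omega$ be the closed operator from $\ell^2\Lambda$ to $\ell^2(\Gamma\times S)$ whose $(\gamma,s)$-coordinate is the inner product with $\xi_{\gamma,s}/|\xi_{\gamma,s}|$ if $(\gamma,s)$ is bad, and is $0$ otherwise. Write $e_\lambda$ and $e_{\gamma,s}$ for the standard basis vectors. By \eqref{mt} we have $\int_Y|A_\omega e_1|^2=\varepsilon_R$, so $A_\omega$ is densely defined a.e.

Let $U_\omega$ be the partial isometry in the polar decomposition of $A_\omega$. Then $U_\omega^*U_\omega=1-\Pi^R_\omega$, and $U_\omega^*e_{\gamma,s}=0$ unless $(\gamma,s)$ is bad. By \eqref{mt} again,
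\[\int_Y|(1-\Pi^R_\omega)e_1|^2=\int_Y|U_\omega e_1|^2=\sum_s\int_X|U_\omega^*e_{1,s}|^2\le\varepsilon_R.\]
The claim follows by monotonicity and equivariance.

Thus $\|\Pi^Ra(s)-a(s)\|_2\to0$ a.e. By \eqref{weak}, the functions $u_R$ are Cauchy in measure with respect to $\|\cdot\|_2$. Their limit $u$ satisfies $su-u=a(s)$, and it is square summable on almost every $\Lambda$-orbit.

\emph{Step 3: the primitive is thin.} We restore the parameter $W$. The function $(|u|-\varepsilon)_+$ is summable on almost every $\Lambda$-orbit in $\Omega\times W$. Retract it radially, on each such orbit, onto the $\ell^1$-ball of radius $k$. The result $u_{\varepsilon,k}$ satisfies
\[\|u_{\varepsilon,k}\|<\infty,\qquad\|su_{\varepsilon,k}-u_{\varepsilon,k}\|\le2\|a(s)\|.\]
Apply \eqref{weak} with $p=1$, and let $k\to\infty$ and then $\varepsilon\to0$. Monotone convergence gives
\[m\{\omega\in X:\|u\|>R\}\le C\sum_s\int_X\min(1,2\|a(s)\|/R)\,dm.\]
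The right side tends to $0$ as $R\to\infty$.
\end{proof}

\section{Rounding and singular triangles}\label{sec:round}

Let $\Lambda$ be hyperbolic, with Gromov product $(x|y)_o$. The chain construction \cite{GH} gives $\epsilon>0$ and a totally bounded metric $\varrho$ on $\Lambda$ with
\[\tfrac12e^{-\epsilon(x|y)_1}\le\varrho(x,y)\le e^{-\epsilon(x|y)_1}\qquad(x\ne y).\]

Fix $\eta>0$ and a finite ordered $\eta$-dense subset $Z$ of $(\Lambda,\varrho)$. Give $I=[\eta,2\eta]$ the normalized Lebesgue measure. For $t\in I$, let the \emph{rounding} $\pi_t(x)$ be the first point of $Z$ within distance $t$ of $x$. It moves points by at most $2\eta$. If $\pi_tx\ne\pi_ty$, then $t$ lies between $\varrho(x,z)$ and $\varrho(y,z)$ for some $z\in Z$. Hence
\begin{equation}\label{cut}
|\{t\in I:\pi_tx\ne\pi_ty\}|\le|Z|\,\varrho(x,y)/\eta.
\end{equation}

A triple $\tau$ in $\Lambda$ is \emph{singular at $(o,t)\in\Lambda\times I$} if $\pi_t(o\ii\tau)$ consists of three distinct points and has $\varrho$-diameter at least $5\eta$.

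\begin{lemma}\label{lem:sing}
There is $M=M(\Lambda,\eta,Z)$ such that every triple $\tau$ satisfies
\[\int_I\#\{o:\tau\text{ is singular at }(o,t)\}\,dt\le M.\]
For each $\tau$, only finitely many $o$ occur.
\end{lemma}

\begin{proof}
Let $\tau=(x,y,z)$ and choose three geodesic sides. Suppose $\tau$ is singular at $(o,t)$ for some $t$. Then $o\ii\tau$ has $\varrho$-diameter $\ge\eta$. So $o$ lies within a distance $r=r(\eta)$ of a vertex $p$ on a side, say $[x,y]$. This proves the last assertion.

Put $k=(y|z)_x-d(x,p)$. The triangle inequality gives $(y|z)_p\ge k$ and $(x|z)_p\ge-k$. So two entries of $o\ii\tau$ are at $\varrho$-distance at most $e^{-\epsilon(|k|-r)}$. By \eqref{cut}, the set of $t$ for which $\tau$ is singular at $(o,t)$ has measure at most $Ce^{-\epsilon|k|}$. Summing over $o\in pB_r$ and over $p$ gives a bounded number of geometric series.
\end{proof}

For a $(\Gamma,\Lambda)$-coupling and a triple $\tau$ in $\Gamma$, the lemma and \eqref{mt} give
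\begin{equation}\label{count}
\int_{Y\times I}\#\{\gamma:f_\omega(\gamma\tau)\text{ is singular at }(1,t)\}\le M\,m(X).
\end{equation}
No integrability is needed here. Summing over orbits of triangles gives our basic estimate.

\begin{lemma}\label{lem:volume}
Let $K$ be a $\Gamma$-complex with $N$ orbits of triangles. Suppose that for a.e.\ $(\omega,t)$, the map $f_\omega$ sends some triangle of $K$ to a triple that is singular at $(1,t)$. Then $\Vol(\Omega)\le MN$.\qed
\end{lemma}

Singular triples are detected by cohomology.

\begin{lemma}\label{lem:class}
Let $c$ be a finitely supported integer $n$-cocycle on $P(\Lambda)$, with $n\ge2$. For $\eta$ small enough there are uniformly bounded integer $n$-cocycles $c_t$ on $\calS_*(\Lambda)$, measurable in $t\in I$, with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item The cocycle $c_t\iota$ is finitely supported and represents the class of $c$ in $H^n(\Lambda;\bbZ\Lambda)$.
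\item If $c_t(\sigma)\ne0$, then $\pi_t\sigma$ has $n+1$ distinct points and diameter at least $10\eta$. In particular $\sigma$ contains a triple that is singular at $(1,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The acyclic carrier theorem gives a chain map $\psi:\calS_*(\Lambda)\to C_*(P(\Lambda))$ carried by hulls. It also gives a homotopy from $\psi\iota$ to the identity carried by hulls. So $\tilde c=c\psi$ is a cocycle, and $\tilde c\iota$ differs from $c$ by the coboundary of a finitely supported cochain.

If $\tilde c(\sigma)\ne0$, then a geodesic between two distinct points of $\sigma$ meets a fixed finite set. So for small $\eta$, the cocycle $\tilde c$ vanishes on simplices of $\varrho$-diameter $<10\eta$. Put $c_t=\tilde c\,\pi_t$. This gives (2), and the $c_t$ are uniformly bounded because $Z$ is finite.

The chain maps $\iota$ and $\pi_t\iota$ are joined by a homotopy carried by $\calS_*(\sigma\cup\pi_t\sigma)$. All but finitely many $(n-1)$-simplices $\sigma$ of $P(\Lambda)$ have $\varrho$-diameter $<\eta$, and $\tilde c$ vanishes on their carriers. This gives (1).
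\end{proof}

Rounding also gives an integer-valued substitute for a bicombing.

\begin{lemma}\label{lem:q}
There are a finite measure space $W$, a constant $M'$, and an antisymmetric $\Lambda$-equivariant map $q:\Lambda\times\Lambda\to L^1(\Lambda\times W;\bbZ)$ such that
\[\|q(x,y)\|_{L^1}\ge d(x,y),\qquad\|q(x,y)+q(y,z)+q(z,x)\|_{L^1}\le M'.\]
\end{lemma}

\begin{proof}
Take $\eta=1/20$. Let $W$ be the product of $I$ with the set of pairs $z<z'$ in $Z$ such that $\varrho(z,z')\ge5\eta$. Define $q(x,y)(o,t,z,z')$ to be $1$ if $(\pi_t(o\ii x),\pi_t(o\ii y))=(z,z')$, to be $-1$ if this pair is $(z',z)$, and to be $0$ otherwise.

This vanishes unless $o$ is near a geodesic $[x,y]$, so $q(x,y)\in L^1$. If $x\ne y$ and $o$ lies on $[x,y]$, then the two rounded points are at distance at least $\frac12-4\eta\ge5\eta$. This gives the lower bound. The sum around a triple vanishes at $(o,t)$ unless the triple is singular there. So $M'=3M$ works.
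\end{proof}

\section{Thin primitives and majority vote}\label{sec:two}

The next proposition does not use hyperbolicity. It says that a class in degree two that has a random thin primitive was already trivial.

\begin{proposition}\label{prop:vote}
Let $\Lambda$ be finitely presented and non-amenable, with $\bt(\Lambda)=0$. Let $\Lambda$ act on the right on a probability space $Y$, preserving the measure. Let $\theta_y$ be integer $1$-cochains on $P(\Lambda)$, measurable in $y$, such that
\begin{equation}\label{thin}
\sum_{o\in\Lambda}|\theta_{yo}(o\ii e)|<\infty\qquad\text{for every edge $e$ and a.e.\ $y$}.
\end{equation}
Suppose that $\delta\theta_y$ equals a fixed cochain $c$ for all $y$ in a set $E$ of positive measure. Then $c$ is the coboundary of a finitely supported integer cochain.
\end{proposition}

\begin{proof}
Put $a_{y,y'}=\theta_y-\theta_{y'}$ if $y,y'\in E$, and $a_{y,y'}=0$ otherwise. These are cocycles. The space $\Lambda\times Y\times Y$, with the actions
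\[\lambda(x,y,y')o=(\lambda xo,\;y\lambda\ii,\;y'\lambda\ii),\]
is a $(\Lambda,\Lambda)$-coupling. On it, $(x,y,y')\mapsto x\cdot a_{yx,y'x}$ is a family of cocycles, which is thin by \eqref{thin}. Lemma \ref{lem:vanish} gives functions $u_{y,y'}:\Lambda\to\bbR$ with
\[\delta u_{y,y'}=a_{y,y'},\qquad\sum_o|u_{yo,y'o}(o\ii)|<\infty\quad\text{a.e.}\]

The terms of a convergent series tend to zero, and the action preserves the measure. Therefore
\begin{equation}\label{decay}
u_{y,y'}(x)\to0\quad\text{and}\quad\theta_y(e)\to0\quad\text{in measure, as $x\to\infty$ and $e\to\infty$}.
\end{equation}
This has two consequences. The function $u_{y,y'}$ is constant modulo $\bbZ$, so it is a.s.\ integer-valued. For $y_0,y,y'\in E$ the function $u_{y_0,y}+u_{y,y'}-u_{y_0,y'}$ is constant, so it is a.s.\ zero.

Fix a generic $y_0\in E$, and write $U_y=u_{y_0,y}$. Let $y,y'$ be independent and uniform in $E$. By \eqref{decay}, for all but finitely many $x$ the integers $U_y(x)$ and $U_{y'}(x)$ agree with probability $>0.9$. For such $x$ there is an integer $\bar U(x)$ that equals $U_y(x)$ with probability $>0.9$. Set $\bar U=0$ at the remaining vertices.

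For all but finitely many edges $e$, we also have $\theta_y(e)=0$ with probability $>0.9$. So there is some $y$ for which $\theta_y(e)=0$ and $U_y=\bar U$ at both ends of $e$. Using this $y$,
\[\delta\bar U(e)=\delta U_y(e)=\theta_{y_0}(e)-\theta_y(e)=\theta_{y_0}(e).\]
Thus $\theta_{y_0}-\delta\bar U$ is finitely supported, and its coboundary is $c$.
\end{proof}

We now transfer this across a coupling. Let $\Lambda$ be hyperbolic with $\bt(\Lambda)=0$. Let $c$ represent a non-zero class in $H^2(\Lambda;\bbZ\Lambda)$, and let $c_t$ be given by Lemma \ref{lem:class}. For a $(\Gamma,\Lambda)$-coupling and a simply connected $\Gamma$-complex $K$, consider the family of $2$-cocycles
\[z_{\omega,t}=c_t\circ f_\omega\circ j.\]

\begin{proposition}\label{prop:two}
If $b$ is a thin family of integer $1$-cochains on $K$, then $\delta b_{\omega,t}\ne z_{\omega,t}$ almost everywhere. In particular $z_{\omega,t}\ne0$ almost everywhere.
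\end{proposition}

\begin{proof}
Since $K$ is simply connected, there are augmentation preserving chain maps $k_\omega:C_{\le2}(P(\Lambda))\to C_{\le2}(K)$. Since $\calS_*(\Lambda)$ is acyclic, there are homotopies $H_\omega$ with
\[\iota-f_\omega jk_\omega=\partial H_\omega+H_\omega\partial\qquad\text{in degrees}\le2.\]
We can choose them measurably and so that
\[k_{\gamma\omega\lambda}(\lambda\ii\sigma)=\gamma k_\omega(\sigma),\qquad H_{\gamma\omega\lambda}(\lambda\ii\sigma)=\lambda\ii H_\omega(\sigma).\]
Indeed, by induction on dimension we make the choices for $\omega\in Y$ and for tuples $\sigma$ that begin with $1$, and then extend equivariantly. Each choice is made from a countable set.

Suppose the proposition fails. By Fubini there is $t$ such that $b_{\cdot,t}$ is thin and $\delta b_{\omega,t}=z_{\omega,t}$ on a $\Gamma$-invariant set $E\subset\Omega$ of positive measure. Define
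\[\theta_\omega=b_{\omega,t}\circ k_\omega+c_t\circ H_\omega.\]
This depends only on the point $\Gamma\omega\in\Gamma\backslash\Omega$. For $\omega\in E$,
\[\delta\theta_\omega=c_tf_\omega jk_\omega+c_tH_\omega\partial=c_t\iota.\]
For an edge $e$ we have
\[\theta_{\omega o}(o\ii e)=b_{\omega o,t}(k_\omega e)+c_t(o\ii H_\omega e).\]
The chains $k_\omega e$ and $H_\omega e$ are finite. So the first term is summable over $o$ by thinness, and the second is summable by Lemmas \ref{lem:sing} and \ref{lem:class}(2).

Proposition \ref{prop:vote}, applied to the action of $\Lambda$ on $\Gamma\backslash\Omega$, shows that $c_t\iota$ is trivial in $H^2(\Lambda;\bbZ\Lambda)$. This contradicts Lemma \ref{lem:class}(1).
\end{proof}

\section{Cofilling and integrability}\label{sec:int}

We turn to groups with no cohomology in degree two.

\begin{lemma}\label{lem:cofill}
Let $\Gamma$ be a one-ended hyperbolic group with $H^2(\Gamma;\bbZ\Gamma)=0$. There is $C$ such that every finitely supported integer $2$-cocycle $z$ on $P(\Gamma)$ equals $\delta b$ for an integer cochain $b$ with $|b|_1\le C|z|_1$.
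\end{lemma}

\begin{proof}
The idea is to push every edge away from a point at infinity, spreading it over many disjoint paths.

\emph{Step 1: the boundary.} The space $\partial\Gamma$ is a locally connected continuum without cut points \cite{BM,Bow,Swa}. Suppose that $U\subset\partial\Gamma$ is open and connected while $U-\{\xi\}$ is disconnected. The Mayer--Vietoris sequence of the cover $\{U,\partial\Gamma-\{\xi\}\}$ then gives $\check H^1(\partial\Gamma;\bbZ)\ne0$, contrary to our assumption. So connected open sets remain connected, and hence path connected, after removing finitely many points.

Fix a metric on $\partial\Gamma$, a point $\xi_0\in\partial\Gamma$, and disjoint infinite closed sets $O_1,O_2\subset\partial\Gamma$. For $v\in\Gamma$ choose $i(v)\in\{1,2\}$ so that $O_{i(v)}$ is at distance at least $\frac12\operatorname{dist}(O_1,O_2)$ from $v\ii\xi_0$. Since $B_D$ is finite, there is $r_1>0$ such that for every edge $e=(v,vs)$ of $P(\Gamma)$, the set $O_{i(v)}\cup sO_{i(vs)}$ is at distance $\ge r_1$ from $v\ii\xi_0$.

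Each compact subset of $\partial\Gamma-\{\xi\}$ lies in a connected open set whose closure misses $\xi$. By compactness in $\xi$, we obtain $r_2>0$ and, for each edge $e=(v,vs)$, a connected open set $U_e$ with
\[O_{i(v)}\cup sO_{i(vs)}\subset U_e,\qquad\operatorname{dist}(U_e,v\ii\xi_0)\ge r_2,\]
such that only finitely many different sets $U_e$ occur.

\emph{Step 2: disjoint paths.} Fix $N$, and choose $N$-element sets $A_i\subset O_i$. For each $a\in\partial\Gamma$ choose a geodesic ray from $1$ to $a$, and let $x_L(a)$ be its vertex at distance $L$ from $1$. There is $R$, depending only on $\Gamma$ and $D$, such that:
\begin{itemize}
\item $d(sx_L(a),x_L(sa))\le R$ for all $s\in B_D$;
\item $d(x_L(a),x_L(a'))\le R$ whenever $a,a'$ are close enough, in terms of $L$.
\end{itemize}
Let $G_e$ be the subgraph of the Cayley graph induced on the $R$-neighborhood of $x_L(U_e)$. We claim that for large $L$ and every $e=(v,vs)$, the graph $G_e$ contains $N$ vertex-disjoint paths from $x_L(A_{i(v)})$ to $sx_L(A_{i(vs)})$.

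There are only finitely many configurations $(i(v),s,i(vs),U_e)$, so we may fix one. If the claim fails, then by Menger's theorem there are, for infinitely many $L$, sets $F_L$ of fewer than $N$ vertices of $G_e$ that meet all such paths. Along a subsequence they converge to a set $F\subset\partial\Gamma$ with $|F|<N$. By Step 1 there is a path $\beta$ in $U_e-F$ from $A_{i(v)}-F$ to $sA_{i(vs)}-F$. The $R$-neighborhood of $x_L(\beta)$ contains an edge path of the required kind. These neighborhoods accumulate only on $\beta$, so they miss $F_L$ for large $L$. This contradiction proves the claim.

\emph{Step 3: a contraction.} Take $L$ so large that the claim holds and $x_L$ is injective on each $A_i$. Put
\[\mu(v)=\frac1N\sum_{a\in A_{i(v)}}vx_L(a).\]
Let $p(e)$ be the $v$-translate of the average of the $N$ paths, which we choose to depend only on the configuration. Then $\partial p(e)=\mu(\partial e)$, and the coefficients of $p(e)$ are at most $1/N$ in absolute value.

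Suppose a vertex $y$ lies in $vG_e$. Then $|d(y,v)-L|\le R$. Since $U_e$ is $r_2$-far from $v\ii\xi_0$, any ray from $y$ to $\xi_0$ passes at a bounded distance from $v$. So $v$ is at a bounded distance from the point at time $L$ on a fixed such ray. These bounds do not depend on $N$ or $L$. Hence for every edge $e'$,
\[\sum_e|p(e)(e')|\le C/N.\]
Fix $N$ so that the right side is at most $\frac12$, and then fix $L$.

Choose finite real chains $J_0(v)$ and $J_1(e)$ with
\[\partial J_0(v)=v-\mu(v),\qquad\partial J_1(e)=e-p(e)-J_0(\partial e),\]
using only finitely many chains up to translation. Every finitely supported real $1$-cochain $b$ satisfies
\[b=b\circ p+\delta(b\circ J_0)+(\delta b)\circ J_1,\qquad|b\circ p|_1\le\tfrac12|b|_1.\]
Let $\nu(b)$ be the infimum of $|b-\delta g|_1$ over finitely supported real functions $g$. Applying the last display to each $b-\delta g$ gives $\nu(b)\le\frac12\nu(b)+C|\delta b|_1$. Thus $\nu(b)\le2C|\delta b|_1$.

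\emph{Step 4: integer coefficients.} By assumption $z=\delta b_0$ for a finitely supported integer cochain $b_0$. We may assume $z\ne0$. By Step 3 there is a finitely supported real function $g$ with $|b_0-\delta g|_1\le C|z|_1$. Let $g_0$ be a nearest integer to $g$.

The finitely supported function $|g-g_0|=\operatorname{dist}(g,\bbZ)$ changes by at most $|(b_0-\delta g)(e)|$ along an edge $e$. By non-amenability, $|g-g_0|_1\le C|z|_1$. So $b=b_0-\delta g_0$ has the required norm.
\end{proof}

We will use the following facts about injective hulls, due to Dress and Lang \cite[Propositions 3.1 and 1.3]{Lang}. Let $\mathcal D$ be the set of functions $\rho:\Lambda\to\bbR$ with $\rho(x)+\rho(y)\ge d(x,y)$ for all $x,y$. Put $\rho^*(x)=\sup_y(d(x,y)-\rho(y))$. The iterates of $\rho\mapsto\frac12(\rho+\rho^*)$ decrease pointwise to a function $\bar\rho\in\mathcal D$, and
\[\sup|\bar\rho-\bar\rho'|\le\sup|\rho-\rho'|.\]
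If $\Lambda$ is hyperbolic, there is a constant $\kappa$ such that every $\bar\rho$ takes a value $\le\kappa$. By its construction, the map $\rho\mapsto\bar\rho$ is Borel and $\Lambda$-equivariant.

\begin{proposition}\label{prop:int}
Let $\Gamma,\Lambda$ be non-elementary hyperbolic groups with $\bt(\Gamma)=0$ and $H^2(\Gamma;\bbZ\Gamma)=0$. In every $(\Gamma,\Lambda)$-coupling, the action of $\Lambda$ has an integrable fundamental domain.
\end{proposition}

\begin{proof}
Start with any fundamental domain $X$. With $q$ as in Lemma \ref{lem:q}, define a thin family of integer $1$-cochains on $P(\Gamma)$ by
\[Q_{\omega,w}(\gamma,\gamma')=q(f_\omega\gamma,f_\omega\gamma')(1,w).\]
By \eqref{mt2} and Lemma \ref{lem:q}, $\int_{Y\times W}|\delta Q|_1<\infty$. In particular $\delta Q_{\omega,w}$ is a.e.\ finitely supported.

Apply Lemma \ref{lem:cofill} over $Y\times W$ and extend equivariantly. This is measurable, since only countably many cocycles occur. We get a family $b$ with $\delta b=\delta Q$ and
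\begin{equation}\label{bint}
\int_X\|b(1,s)\|\,dm<\infty\qquad(s\in S).
\end{equation}
By Lemma \ref{lem:vanish}, $Q-b=\delta u$ for a thin family $u$.

Define $U_\omega,V^s_\omega\in L^1(\Lambda\times W)$ by $U_\omega(o,w)=u_{\omega o,w}(1)$ and $V^s_\omega(o,w)=b_{\omega o,w}(1,s)$. Then
\begin{equation}\label{QU}
q(f_\omega(1),f_\omega(s))-V^s_\omega=U_{s\ii\omega}-U_\omega.
\end{equation}
Put
\[\rho_\omega(x)=\|q(x,f_\omega(1))-U_\omega\|_{L^1}+M'.\]
We have $\rho_{\omega\lambda}(x)=\rho_\omega(\lambda x)$. By Lemma \ref{lem:q},
\[\rho_\omega(x)+\rho_\omega(y)\ge\|q(x,y)\|_{L^1}\ge d(x,y),\]
so $\rho_\omega\in\mathcal D$. Since $f_{s\ii\omega}(1)=f_\omega(s)$, Lemma \ref{lem:q} and \eqref{QU} also give
\[\sup|\rho_{s\ii\omega}-\rho_\omega|\le M'+\|b(1,s)\|(\omega).\]

For $\omega\in X$ choose measurably a point $x(\omega)\in\Lambda$ at which $\bar\rho_\omega\le\kappa$. Then $X'=\{\omega x(\omega):\omega\in X\}$ is a fundamental domain. By equivariance, its maps $f'$ satisfy $\bar\rho_\omega(f'_\omega(1))\le\kappa$ for a.e.\ $\omega\in\Omega$. Therefore
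\[d(f'_\omega(1),f'_\omega(s))\le\bar\rho_\omega(f'_\omega(1))+\bar\rho_\omega(f'_\omega(s))\le2\kappa+M'+\|b(1,s)\|(\omega).\]
Both sides are $\Lambda$-invariant functions of $\omega$. So $X'$ is integrable by \eqref{bint}.
\end{proof}

\section{Lower bounds on complexity}\label{sec:lower}

Let $\Lambda$ be a one-ended hyperbolic group. Fix $n\ge2$, a non-zero class in $H^n(\Lambda;\bbZ\Lambda)$, and the corresponding $\eta$ and $c_t$ from Lemma \ref{lem:class}.

\begin{proposition}\label{prop:onto}
Let $\Gamma$ be hyperbolic, and let $K$ be a contractible $\Delta$-complex with a free $\Gamma$-action. Let $\Omega$ be a $(\Gamma,\Lambda)$-coupling in which $X$ and $Y$ are both integrable. Then for a.e.\ $(\omega,t)$, the map $f_\omega$ sends some triangle of $K$ to a triple that is singular at $(1,t)$.
\end{proposition}

\begin{proof}
Write $f=f_\omega$ and $h=h_\omega$. For $\lambda\in\Lambda$ put
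\[A(\lambda)=\Hull(h(\lambda B_D))\subset\Gamma,\qquad E(\lambda)=\lambda B_D\cup f(A(\lambda))\subset\Lambda.\]
Since $Y$ is integrable, $\int_Y|A(1)|\,dm<\infty$. The triples \emph{attached to $\lambda$} are the following:
\begin{itemize}
\item $(\lambda,f\gamma,f\gamma')$, where $\gamma,\gamma'\in A(\lambda)$ are adjacent in the Cayley graph;
\item $(\lambda,\lambda',fh\lambda)$, where $\lambda'\in\lambda B_D$.
\end{itemize}

\emph{Step 1: finiteness.} For a.e.\ $(\omega,t)$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item Only finitely many adjacent pairs $\gamma,\gamma'$ have $\varrho(f\gamma,f\gamma')\ge\eta$.
\item Each $\gamma$ lies in only finitely many sets $A(\lambda)$.
\item Only finitely many $\lambda$ have an attached triple that is singular at $(1,t)$.
\item For each $R$, only finitely many triples in $\Gamma$ of diameter $\le R$ are sent by $f$ to triples singular at $(1,t)$.
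\end{enumerate}
For (i), there are at most $Cd(x,y)$ points $o$ with $\varrho(o\ii x,o\ii y)\ge\eta$. So \eqref{mt} and the integrability of $X$ show that the number in (i) has finite integral over $Y$. Statement (ii) follows from \eqref{mt} and $\int_Y|A(1)|<\infty$.

For (iii), the triples attached to $\lambda$ for $\omega$ are the $\lambda$-translates of those attached to $1$ for $\omega\lambda$. The group $\Lambda$ preserves the measure on $\Gamma\backslash\Omega$. So by Lemma \ref{lem:sing}, the integral over $Y\times I$ of the number in (iii) is at most
\[M\int_Y\big(|S|\,|A(1)|+|B_D|\big)\,dm<\infty.\]
Statement (iv) follows from \eqref{count}. From now on we fix such a pair $(\omega,t)$.

\emph{Step 2: for all but finitely many $\lambda$, the cocycle $c_t$ vanishes on $\calS_n(E(\lambda))$.} By (i)--(iii), after discarding finitely many $\lambda$ we may assume three things. The set $\lambda B_D$ has $\varrho$-diameter $<\eta$. Adjacent points of $A(\lambda)$ have images at $\varrho$-distance $<\eta$. No triple attached to $\lambda$ is singular at $(1,t)$.

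Let $a=\pi_t\lambda$. All points of $\pi_t(\lambda B_D)$ are at distance $<5\eta$ from $a$. If the same holds for $\pi_tf(A(\lambda))$, then $\pi_tE(\lambda)$ has diameter $<10\eta$, and Lemma \ref{lem:class}(2) applies.

Otherwise there is $\gamma\in A(\lambda)$ such that $a'=\pi_tf\gamma$ satisfies $\varrho(a,a')\ge5\eta$. Let $\gamma'\in A(\lambda)$ be a neighbor of $\gamma$. Then $\pi_tf\gamma'$ is at distance $<5\eta$ from $a'$, so it is not $a$. As $(\lambda,f\gamma,f\gamma')$ is not singular, it must equal $a'$. Since $A(\lambda)$ is connected, $\pi_tf$ equals $a'$ on all of $A(\lambda)$, and in particular at $h\lambda$.

In the same way, the triples $(\lambda,\lambda',fh\lambda)$ show that $\pi_t$ equals $a$ on $\lambda B_D$. So $\pi_tE(\lambda)$ has only two points, and Lemma \ref{lem:class}(2) applies again.

\emph{Step 3: the cocycle $c_tf\iota$ on $P(\Gamma)$ has no finitely supported integer primitive.} Let $h_\#:C_*(P(\Lambda))\to C_*(P(\Gamma))$ be a chain map carried by $\sigma\mapsto\Hull(h\sigma)$. The chain maps $\iota$ and $f\iota h_\#$ are both carried by
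\[\sigma\mapsto\calS_*\big(\sigma\cup f(\Hull(h\sigma))\big).\]
So they are joined by a homotopy $H$ with the same carrier. This carrier lies in $\calS_*(E(\lambda))$ for every vertex $\lambda$ of $\sigma$. By Step 2, $c_tH$ is finitely supported.

Suppose $c_tf\iota=\delta\beta$ with $\beta$ finitely supported. Then $\beta h_\#$ is finitely supported by (ii), and
\[c_t\iota=\delta(\beta h_\#+c_tH).\]
This contradicts Lemma \ref{lem:class}(1).

\emph{Step 4: passing to $K$.} Choose a $\Gamma$-equivariant chain map $k:C_*(P(\Gamma))\to C_*(K)$ and a $\Gamma$-equivariant homotopy $J$ from $\iota$ to $jk$. In degree $n-1$ there are finitely many orbits of simplices, so $J\sigma$ is supported within a bounded distance of $\sigma$. By (iv) and Lemma \ref{lem:class}(2), the cochain $c_tfJ$ is finitely supported.

Suppose that no triangle of $K$ is sent to a singular triple. Any three vertices of a simplex of $K$ span a face, so $c_tfj=0$. Then $c_tf\iota=\delta(c_tfJ)$, contradicting Step 3.
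\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $K$ be the Cayley complex of a presentation realizing $T(\Gamma)$. By Proposition \ref{prop:two}, $z_{\omega,t}\ne0$ almost everywhere. By Lemma \ref{lem:class}(2), the hypothesis of Lemma \ref{lem:volume} holds. Hence $\Vol(\Omega)\le M\cdot T(\Gamma)$, where $M$ depends only on $\Lambda$ and our fixed choice of class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $K$ be a complex realizing $\Cx_2(\Gamma)$. There are three cases.

\emph{Case 1: $\bt(\Lambda)>0$.} The number of orbits of edges of $K$ is at least $\bt(\Gamma)$. So \eqref{gab} gives the theorem with $\alpha=\bt(\Lambda)$.

\emph{Case 2: $\bt(\Lambda)=0$ and $H^2(\Lambda;\bbZ\Lambda)\ne0$.} The proof of Theorem \ref{B} applies to $K$.

\emph{Case 3: $\bt(\Lambda)=0$ and $H^2(\Lambda;\bbZ\Lambda)=0$.} The group $\Gamma$ is non-amenable, and $\bt(\Gamma)=0$ by \eqref{gab}. So both groups are one-ended.

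We claim that $H^2(\Gamma;\bbZ\Gamma)=0$. If not, apply the construction preceding Proposition \ref{prop:two} to the opposite coupling, with the complex $P(\Lambda)$ and a non-zero class of $\Gamma$. By \eqref{count} and Lemma \ref{lem:class}, the resulting family $z$ of integer cocycles on $P(\Lambda)$ has integrable $\ell^1$-norm. Lemma \ref{lem:cofill} gives a family of integer primitives with integrable $\ell^1$-norm. This family is thin by \eqref{mt2}, contradicting Proposition \ref{prop:two}.

Proposition \ref{prop:int} therefore applies both to $\Omega$ and to its opposite, and we may take $X$ and $Y$ integrable. Proposition \ref{prop:onto} and Lemma \ref{lem:volume} give $\Vol(\Omega)\le M\cdot\Cx_2(\Gamma)$. Again $M$ depends only on $\Lambda$ and the chosen class.
\end{proof}

\section{Self-couplings and isomorphic subgroups}\label{sec:self}

\begin{proof}[Proof of Theorem \ref{C}]
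Define
\[v(\Lambda)=\inf\frac{\Cx_2(\Gamma')}{\Vol(\Omega')},\]
where the infimum is over all hyperbolic groups $\Gamma'$ and all $(\Gamma',\Lambda)$-couplings $\Omega'$. Theorem \ref{A} and the trivial coupling give $\alpha(\Lambda)\le v(\Lambda)\le\Cx_2(\Lambda)$.

Let $\Omega$ be a $(\Gamma,\Lambda)$-coupling. Composing with $\Omega$ turns a $(\Gamma',\Gamma)$-coupling into a $(\Gamma',\Lambda)$-coupling, and multiplies its volume by $\Vol(\Omega)$. Hence $v(\Lambda)\le v(\Gamma)/\Vol(\Omega)$. The opposite coupling gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $\mathcal R$ be the orbit equivalence relation. An isomorphism $\mathcal R\cong\mathcal R^t$ is a stable orbit equivalence with compression constant $t$. It gives a self-coupling of $\Lambda$ of volume $t^{\pm1}$ \cite[\S3]{Fur}. So $t=1$ by Theorem \ref{C}.

By Popa--Vaes \cite{PV}, $L^\infty(Z)$ is the unique Cartan subalgebra of $L^\infty(Z)\rtimes\Lambda$ up to unitary conjugacy. An isomorphism of this factor with its amplification by $t$ can therefore be made to preserve the Cartan subalgebras. It then induces an isomorphism $\mathcal R\cong\mathcal R^t$ \cite{FM}.
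\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Let
\[G=\langle x,y,z,p,q\mid[x,y],[y,z],[x,z],[x,p],[y,q]\rangle.\]
Its Salvetti complex is a $3$-torus with two $2$-tori attached, one along the circle $x$ and one along the circle $y$. It has no free faces, so its universal cover is a geodesically complete CAT(0) cube complex \cite[II.5.10]{BH}. The defining graph is not a join, so $G$ contains a rank one isometry \cite{BC}. Hence there is no Euclidean factor.

Let $G_n$ be the kernel of the map $G\to\bbZ/n$ that sends $z$ to $1$ and kills the other generators. Let $G'_n$ be the kernel of the map $G\to(\bbZ/n)^2$ that sends $x,y$ to the standard basis and kills the other generators. Their indices are $n$ and $n^2$.

In both covers the preimage of the $3$-torus is a single $3$-torus. Its fundamental group has basis $(x,y,z^n)$ in the first cover and $(x^n,y^n,z)$ in the second. In both covers, each of the two $2$-tori has exactly $n$ lifts. The lifts of the first are attached along circles freely homotopic to the first basis element, and the lifts of the second along circles freely homotopic to the second.

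After a homotopy of the attaching maps, both covers become the same space: a $3$-torus with $n$ two-dimensional tori attached along each of two coordinate circles. Hence $G_n\cong G'_n$.
\end{proof}

\end{document}
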